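\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\p{\partial}
\def\R{\mathbb{R}}
\def\Dt{\mathcal{D}_t}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Compressible Euler equations in physical vacuum]
{A priori estimates of Beale--Kato--Majda type for the free-boundary compressible Euler equations in physical vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish a priori estimates for a polytropic gas surrounded by a physical vacuum, for every adiabatic exponent $\gamma>1$ and every dimension $d\ge2$. They hold for as long as the divergence and the curl of the velocity, and its tangential derivative along the vacuum boundary, belong to $L^1_tL^\infty_x$. No bound on the density gradient or on the geometry of the boundary is assumed at positive times. Hence a smooth solution breaks down only if one of these three norms diverges or the boundary touches itself. For periodic flows without vacuum, the divergence and the curl suffice.
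\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{The compressible Euler equations in Eulerian variables}
Consider a gas with density $\rho$, velocity $u$ and pressure $p=\rho^\gamma$, $\gamma>1$, which fills a bounded domain $\Omega(t)\subset\R^d$, $d\ge2$, with boundary $\Gamma(t)$. Let $D$ be the spatial gradient, let $\Dt=\p_t+u\cdot D$, and set
\[
\kappa=\gamma-1,\qquad a=\gamma/\kappa,\qquad r=a\rho^{\kappa}.
\]
The function $r$ is the enthalpy. The motion is governed by
\begin{subequations}\label{euler}
\begin{alignat}{2}
\Dt u+Dr&=0 &\quad&\text{in }\Omega(t),\label{euler.a}\\
\Dt r+\kappa r\Div u&=0 &&\text{in }\Omega(t),\label{euler.b}\\
r&=0 &&\text{on }\Gamma(t),\\
(\rho,u)&=(\rho_0,u_0) &&\text{on }\Omega(0)=\Omega,
\end{alignat}
\end{subequations}
and $\Gamma(t)$ is transported by $u$. We represent the vorticity by the matrix $\omega=Du-Du^T$, where $(Du)^i_k=u^i,_k=\p_ku^i$.

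\subsection{Physical vacuum}
The initial domain $\Omega$ is smooth, bounded and connected, with boundary $\Gamma$. We assume that $\rho_0^\kappa\in C^\infty(\overline\Omega)$ vanishes on $\Gamma$ and that, for some $M_0\ge1$,
\begin{equation}\label{vac}
\rho_0^\kappa(x)\ge M_0^{-1}\dist(x,\Gamma)\quad\text{in }\Omega .
\end{equation}
This is the physical vacuum condition of \cite{Liu}. It is imposed only at $t=0$.

\subsection{The Lagrangian variables on $\Omega$}
Let $\eta$ be the flow of $u$, with $\eta(x,0)=x$, and put
\[
v=\eta_t,\qquad F=D\eta,\qquad A=F^{-1},\qquad J=\det F,\qquad w=J^{-\kappa}.
\]
Then $\rho\circ\eta=\rho_0/J$, and by the Piola identity \eqref{euler} becomes
\begin{equation}\label{lag}
\rho_0v^i_t+(\rho_0^\gamma\,w\,A^k_i),_k=0\quad\text{in }\Omega .
\end{equation}
A \emph{smooth solution} on $[0,T]$ is a solution $\eta\in C^\infty(\overline\Omega\times[0,T])$ of \eqref{lag} for which each $\eta(t)$ is an embedding of $\overline\Omega$.

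\subsection{The higher-order energy function}
Fix an integer $m$ and a number $\delta$ with
\begin{equation}\label{range}
m>\nu+1,\qquad 0<\delta<1-\frac{\nu}{m-1},\qquad\text{where }\ \nu=d+a=d+1+\frac1{\gamma-1}.
\end{equation}
For $j\ge1$ let
\[
G_j=(\p_t^jF)A=(D\Dt^{j-1}u)\circ\eta .
\]
Our energy is built from time derivatives of \eqref{lag} only:
\begin{equation}\label{energy}
E(t)=\int_\Omega\rho_0|\p_t^mv|^2\,dx+\sum_{n\ge1}\ \sum_{j_1+\dots+j_n=m}\int_\Omega|G_{j_1}|^2\cdots|G_{j_n}|^2\,w\rho_0^\gamma\,dx .
\end{equation}
We take $M_0$ so large that, in addition to \eqref{vac},
\begin{equation}\label{data}
E(0)+\|\rho_0\|_\infty+\|Du_0\|_\infty+[\omega(0)]_\delta+\sum_{j=2}^{m-1}\int_\Omega|G_j(0)|^{\frac{2(m-1)}{j-1}}\rho_0^\gamma\,dx\le M_0 .
\end{equation}
The exponents in the sum are those that interpolate between $G_1\in L^\infty$ and $G_m\in L^2$. H\"older norms on $\Omega(t)$ refer to the intrinsic distance; see Section \ref{sec:not}.

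\subsection{Main result}
Let $D_\Gamma$ denote the derivative tangent to $\Gamma(t)$, and define
\begin{align*}
b(t)&=\|\Div u\|_{L^\infty(\Omega(t))}+\|\omega\|_{L^\infty(\Omega(t))}+\|D_\Gamma u\|_{L^\infty(\Gamma(t))},\\
\mathcal N(t)&=E(t)+\|Du\|_{C^\delta(\Omega(t))}+\|Dr\|_{C^{(1+\delta)/2}(\Omega(t))}+\sup_{\Gamma(t)}|Dr|^{-1}.
\end{align*}

\begin{theorem}\label{main}
Assume \eqref{vac}, \eqref{range} and \eqref{data}. There are positive constants $C$ and $T_0$, depending only on $d,\gamma,m,\delta,\Omega$ and $M_0$, such that every smooth solution on $[0,T]$ satisfies, for all $t\in[0,T]$,
\begin{align}
\mathcal N(t)&\le C\exp\Big(Ct+C\int_0^t\|Du(s)\|_\infty\,ds\Big),\label{main1}\\
\mathcal N(t)&\le\exp\exp\Big(C+Ct+C\int_0^tb(s)\,ds\Big).\label{main2}
\end{align}
Moreover, $\mathcal N(t)\le C$ for $t\le\min(T,T_0)$.
\end{theorem}

\begin{corollary}\label{cont}
Let $[0,T^*)$ be the maximal interval of existence of a smooth solution, with $T^*<\infty$. Then either
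\[
\int_0^{T^*}b(t)\,dt=\infty,
\]
or $\eta(t)$ converges in $C^1(\overline\Omega)$, as $t\to T^*$, to an immersion which sends two distinct points of $\Gamma$ to the same point.
\end{corollary}

In particular, the Lipschitz norm of the velocity controls every singularity other than self-intersection. For radial flows in a ball, $b\le C\|\Div u\|_\infty$ by the divergence theorem, so the divergence alone does.

Two limitations should be stated. First, we have not been able to decide whether the boundary term in $b$ can be removed. It cannot be removed by an estimate at fixed time, since gradients of harmonic functions are admissible initial velocities. Second, $m$ is an integer and the solutions are smooth, although the constants depend only on \eqref{vac} and \eqref{data}. We do not prove Corollary \ref{cont} for the rough solutions of \cite{IT}.

\subsection{History of prior results}
Coutand, Lindblad and Shkoller \cite{CLS} obtained a priori estimates for \eqref{euler} on a short time interval. Their computation is carried out for $d=3$ and $\gamma=2$, and its highest time derivatives are those of \eqref{energy} with $m=8$; in that case \eqref{range} allows $m=7$. Solutions were constructed by Coutand and Shkoller \cite{CS} and by Jang and Masmoudi \cite{JM}.

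The closest earlier work is that of Ifrim and Tataru \cite{IT}. They proved well-posedness in weighted spaces $\mathbf H^{2k}$ for all real $2k>\nu+1$, where $2k$ counts time derivatives as $m$ does here. They also proved energy estimates and a continuation criterion. Apart from excluding self-intersection, these require $Dr$ and the $\dot C^{1/2}$ norm of $u$ to remain bounded, and require
\begin{equation}\label{IT}
\int_0^T\Big(\|Du\|_\infty+\sup_{y,y'\in\Omega(t)}\frac{|Dr(y)-Dr(y')|}{r(y)^{1/2}+r(y')^{1/2}+|y-y'|^{1/2}}\Big)dt<\infty .
\end{equation}
The second term in \eqref{IT} controls, in particular, the $C^{1,1/2}$ regularity of $\Gamma(t)$. Liu and Luo \cite{LL} extended this theory to variable entropy, with hypotheses of the same kind. Theorem \ref{main} removes all of the hypotheses on $r$, and it replaces $\|Du\|_\infty$ by the smaller quantity $b$. Its conclusion bounds the control parameters of \cite{IT}, so the higher Sobolev norms are then propagated by the estimates of that paper.

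The model for \eqref{main2} is the theorem of Beale, Kato and Majda \cite{BKM}. For incompressible flows with a free surface, criteria of this type are given in \cite{WZZZ,Gi}. In \cite{Gi} a derivative of the velocity on the surface also appears. Both papers assume bounds on the curvature of the surface.

We borrow from \cite{CLS} the time-differentiated energy and the use of the curl to make it coercive. The new point is that this energy closes by itself, with growth governed by $\|Du\|_{L^1_tL^\infty_x}$, because intermediate derivatives can be interpolated in time along each particle path. Since $Dr=-\Dt u$, the regularity of $r$ and of $\Gamma(t)$ then follows. The remaining estimates lose only powers of $\exp\int\|Du\|_\infty\,dt$, and a logarithmic inequality absorbs this loss.

\subsection{The case without vacuum}
Away from vacuum, the classical continuation criteria \cite{Ma,Ch} involve the gradient of the density, or of the sound speed, as well as the velocity. Our argument removes this hypothesis too.

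\begin{theorem}\label{torus}
Let $(\rho,u)$ be a smooth solution of \eqref{euler.a}--\eqref{euler.b} on $\mathbb T^d\times[0,T^*)$, with $\rho_0>0$ and $T^*<\infty$. If
\[
\int_0^{T^*}\big(\|\Div u\|_\infty+\|\omega\|_\infty\big)\,dt<\infty,
\]
then the solution extends smoothly past $T^*$.
\end{theorem}

The divergence cannot be dropped, since plane waves form shocks with $\omega=0$.

\section{Notation and weighted spaces}\label{sec:not}

\subsection{Constants and norms}
Matrices carry the Euclidean norm, and their divergence is taken row by row. Repeated indices are summed. The letter $C$ denotes constants with the dependence stated in Theorem \ref{main}. We set
\[
B(t)=\|Du(t)\|_\infty,\qquad \overline B(t)=M_0+\sup_{[0,t]}B,\qquad \Lambda(t)=\exp\int_0^t(1+B)\,ds,
\]
and we write $P$ for any quantity of the form $C\Lambda(t)^C$. Since $\Lambda$ increases, a bound by $P$ at an earlier time is also a bound by $P$ at time $t$.

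Let $d_t(y,y')$ be the infimum of the lengths of the paths from $y$ to $y'$ in $\overline{\Omega(t)}$. We put
\[
[f]_\delta=\sup_{y\ne y'}\frac{|f(y)-f(y')|}{d_t(y,y')^\delta},\qquad \|f\|_{C^\delta}=\|f\|_\infty+[f]_\delta .
\]
From $F_t=G_1F$, $|G_1|\le B$ and \eqref{vac} we obtain
\begin{gather}
|F|+|A|+J+J^{-1}\le P,\qquad P^{-1}|x-x'|\le d_t(\eta(x),\eta(x'))\le P|x-x'|,\label{flow}\\
r\ge P^{-1}\dist(\cdot,\Gamma(t))\ \text{ in }\Omega(t),\qquad |Dr|\ge P^{-1}\ \text{ on }\Gamma(t).\label{nondeg}
\end{gather}

\subsection{A weighted embedding}
Let $d\mu=\rho_0^\gamma\,dx$. By \eqref{vac}, $\rho_0^\gamma\ge C^{-1}\dist(\cdot,\Gamma)^a$. Hence, for any ball $B_s$ of radius $s\le1$ centered in $\overline\Omega$,
\begin{equation}\label{measure}
\mu(B_s\cap\Omega)\ge C^{-1}s^\nu .
\end{equation}

\begin{lemma}\label{morrey}
Let $k>\nu$ and $f\in C^1(\overline\Omega)$, and suppose that $\int_\Omega\rho_0f\,dx=0$. Then $\|f\|_{C^{1-\nu/k}(\Omega)}\le C_k\|Df\|_{L^k(\mu)}$.
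\end{lemma}

\begin{proof}
Since $a/(k-1)<1$, H\"older's inequality gives
\[
\int_{B_s\cap\Omega}|Df|\,dx\le\|Df\|_{L^k(\mu)}\Big(\int_{B_s\cap\Omega}\rho_0^{-\gamma/(k-1)}dx\Big)^{1-1/k}\le C_ks^{d-\nu/k}\|Df\|_{L^k(\mu)} .
\]
Morrey's growth theorem bounds the H\"older seminorm. Each component of $f$ vanishes somewhere in $\Omega$, and this bounds the supremum.
\end{proof}

\section{The Lagrangian vorticity and differentiation formulas}

\subsection{Differentiating the cofactor matrix}
We have
\begin{equation}\label{diff}
w_t=-\kappa w\tr G_1,\qquad A_t=-AG_1,\qquad \p_tG_j=G_{j+1}-G_jG_1 .
\end{equation}
Assign the weight $j$ to each entry of $G_j$. By induction from \eqref{diff},
\begin{equation}\label{cof}
\p_t^m(wA)=-wA\big(G_m+\kappa(\tr G_m)I+R\big),
\end{equation}
where the entries of $R$ are polynomials in those of $G_1,\dots,G_{m-1}$, homogeneous of weight $m$.

Let $\mathcal R$ be the vector of all monomials of weight $m$ in the entries of $G_1,\dots,G_{m-1}$. Then $|R|\le C|\mathcal R|$, and $|\mathcal R|^2$ is comparable to the sum of the products with $n\ge2$ in \eqref{energy}. Also, by \eqref{diff},
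\begin{equation}\label{Rt}
|R_t|+|\mathcal R_t|\le C\big(|G_1||G_m|+Q\big),\qquad
Q:=\sum_{\substack{j_1+\dots+j_n=m+1\\ 1\le j_i\le m-1}}|G_{j_1}|\cdots|G_{j_n}| .
\end{equation}
Every product in $Q$ has at least two factors.

\subsection{The vorticity}
By \eqref{euler.a}, $G_2=-(D^2r)\circ\eta$ is symmetric. Together with \eqref{diff}, this gives
\begin{equation}\label{vort}
\Dt\omega=-\omega\,Du-Du^T\omega .
\end{equation}
It also gives $F^TF_{tt}=F_{tt}^TF$. Apply $\p_t^{m-2}$ to this identity, and multiply by $A^T$ on the left and by $A$ on the right. The result is
\begin{equation}\label{curl}
G_m-G_m^T=\sum_{l=1}^{m-2}\binom{m-2}{l}\big(G_{m-l}^TG_l-G_l^TG_{m-l}\big)=O(|\mathcal R|).
\end{equation}

\subsection{An elliptic system for the velocity}
Applying $\Dt$ to \eqref{euler.a} and using \eqref{euler.b}, we find
\begin{equation}\label{ell1}
\kappa D(r\Div u)+Du^TDr=f,\qquad f:=\Dt^2u .
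\end{equation}
Let $\mathcal AX=X+\kappa(\tr X)I$, so that $\mathcal AX:X\ge|X|^2$. Since $1+\kappa=a\kappa$, equation \eqref{ell1} is equivalent to
\begin{equation}\label{ell2}
\Div\big(r^a(\mathcal ADu-\omega)\big)=a\,r^{a-1}f .
\end{equation}

\section{An interpolation inequality along particle paths}

Write $\langle g\rangle_K$ for the mean of $g$ over a time interval $K$. Fix $t\in(0,T]$, and define on $\Omega\times[0,t]$
\[
\phi=M_0+|G_1|,\qquad h=|G_m|+\phi^m+\sum_{j=2}^{m-1}|G_j(\cdot,0)|^{\frac{m-1}{j-1}} .
\]
For $s\in[0,t]$ let
\[
\beta(s)=\sup_{s\in K\subset[0,t]}\big\langle(M_0+B)^{1/2}\big\rangle_K^2 .
\]
The Hardy--Littlewood maximal theorem in $L^2$ gives
\begin{equation}\label{beta}
B\le\beta,\qquad \int_0^t\beta\,ds\le C\int_0^t(M_0+B)\,ds\le C\log\Lambda(t).
\end{equation}
The exponent $1/2$ in the definition of $\beta$ is what allows $B$ to be merely integrable. The proof of the next lemma adapts the interval selection behind the Gagliardo--Nirenberg inequality \cite{Ni}; see \cite{MS} for related pointwise inequalities.

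\begin{lemma}\label{interp}
Let $x\in\Omega$ and $0<s\le t$. Then
\begin{equation}\label{int1}
\int_0^s\frac{Q^2w}{\beta}\,ds'\le C\int_0^s\beta h^2w\,ds' .
\end{equation}
Furthermore, let $0<\sigma<1$ and $q=2-\frac{\sigma}{m-1}$, and define $H=H(x,s)$ by
\[
H^q=\int_0^s\Big(\frac1s+(s-s')^{\sigma-1}\Big)h(x,s')^2\,ds' .
\]
Then, for $1\le j\le m-1$,
\begin{equation}\label{int2}
|G_j(x,s)|\le CH^{j/m},\qquad |G_j(x,s)|\le C\,\overline B(s)\,H^{\frac{j-1}{m-1}} .
\end{equation}
\end{lemma}

\begin{proof}
The point $x$ is fixed throughout. For an interval $K\subset[0,t]$ put
\[
\phi_K=\langle\phi^{1/2}\rangle_K^2\ge1,\qquad h_K=\langle h\rangle_K\ge1,\qquad \tau_K=(\phi_K/h_K)^{1/(m-1)} .
\]
Call $K$ \emph{admissible} if $|K|=\tau_K$, or if $0\in K$ and $|K|\le\tau_K$.

The length $\tau_K$ depends continuously on $K$ and is at least $(\max h)^{-1/(m-1)}$. By the intermediate value theorem, each $s>0$ is therefore the right endpoint of an admissible interval, which either contains $0$ or has length at least $(\max h)^{-1/(m-1)}$. Proceeding from right to left, we can partition $[0,s]$ into finitely many admissible intervals.

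\smallskip\noindent\textbf{Bounds on an admissible interval.}
Let $K$ be admissible, and write $\tau=\tau_K$. Jensen's inequality gives $\phi_K\le\langle\phi\rangle_K\le h_K^{1/m}$. Hence $\tau^{m-1}\langle\phi\rangle_K^m\le\phi_K\le\langle\phi\rangle_K$, and so
\begin{equation}\label{small}
\tau\phi_K\le1,\qquad\int_K|G_1|\,ds'\le1 .
\end{equation}
We claim that
\begin{equation}\label{claim}
\sup_K|G_j|\le C\phi_K\tau^{1-j},\qquad 1\le j\le m-1 .
\end{equation}
Let $s_0$ be the left endpoint of $K$, and let $\tilde F=FA(s_0)$. Then $\p_t^j\tilde F=G_j\tilde F$. By \eqref{small}, $|\tilde F|+|\tilde F^{-1}|\le C$ on $K$, and $\sup_Kw\le C\inf_Kw$. Let $\Pi$ be the Taylor polynomial of $\tilde F_t$ at $s_0$ of degree $m-2$. On $K$ we have, for $0\le l\le m-2$,
\begin{equation}\label{taylor}
|\p_t^l(\tilde F_t-\Pi)|\le C|K|^{m-1-l}h_K\le C\phi_K\tau^{-l}.
\end{equation}
It remains to prove the same bound for $\p_t^l\Pi$.

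If $|K|=\tau$, then \eqref{taylor} with $l=0$ gives $\langle|\Pi|^{1/2}\rangle_K^2\le C\phi_K$. All quasi-norms on the polynomials of degree at most $m-2$ are equivalent. After rescaling $K$ to unit length, we obtain $|\p_t^l\Pi|\le C\phi_K\tau^{-l}$.

If $s_0=0$, then $|G_1(0)|\le M_0\le\phi_K$. For $2\le j\le m-1$, the last term in $h$ and the inequality $\phi_K\ge1$ give
\[
|G_j(0)|\le h_K^{\frac{j-1}{m-1}}=\phi_K^{\frac{j-1}{m-1}}\tau^{1-j}\le\phi_K\tau^{1-j}.
\]
Since $|K|\le\tau$, we again have $|\p_t^l\Pi|\le C\phi_K\tau^{-l}$. This proves \eqref{claim}.

\smallskip\noindent\textbf{Proof of \eqref{int1}.}
By \eqref{claim} and \eqref{small}, a product in $Q$ with $n\ge2$ factors is bounded on $K$ by
\[
C(\tau\phi_K)^n\tau^{-m-1}\le C\phi_K^2\tau^{1-m}=C\phi_Kh_K .
\]
Since $\beta\ge\phi_K$ on $K$,
\[
\int_K\frac{Q^2w}{\beta}\,ds'\le C|K|\,\phi_Kh_K^2\,\inf_Kw\le C\int_K\beta h^2w\,ds' .
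\]
Summing over the partition of $[0,s]$ gives \eqref{int1}.

\smallskip\noindent\textbf{Proof of \eqref{int2}.}
Let $K$ be admissible with right endpoint $s$. If $K=[0,s]$, then $h_K^q\le h_K^2\le H^q$. Otherwise $h_K^{-1}\le|K|^{m-1}$, and so
\[
h_K^q\le|K|^\sigma h_K^2\le|K|^{\sigma-1}\int_Kh^2\,ds'\le H^q .
\]
In both cases $h_K\le H$. With $\theta=\frac{j-1}{m-1}$, \eqref{claim} reads $|G_j|\le C\phi_K^{1-\theta}h_K^\theta$. The two bounds in \eqref{int2} follow from $\phi_K\le h_K^{1/m}$ and $\phi_K\le\overline B(s)$, respectively.
\end{proof}

\section{Elliptic estimates}

\subsection{A degenerate Schauder estimate}
Let $B_s^+=\{|z|\le s,\ z_d\ge0\}$. Estimates of the following kind are known; see \cite{STV} for equations and \cite{DJ} for systems. We prove the form that we need by the scaling method of Simon \cite{Si}.

\begin{lemma}\label{schauder}
Let $K_0\ge1$ and $\epsilon>0$. Suppose that $U$, $G$ and $\mathbb A$ are smooth on $B_2^+$, that $\mathbb AX:X\ge K_0^{-1}|X|^2$ for all matrices $X$, that $\|\mathbb A\|_{C^\delta}\le K_0$, and that
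\[
\Div\big(z_d^a(\mathbb ADU+G)\big)=0 .
\]
Then, with $C_\epsilon$ depending only on $\epsilon,K_0,d,a,\delta$,
\[
[DU]_{\delta,B_1^+}\le\epsilon[DU]_{\delta,B_2^+}+C_\epsilon\big(\|DU\|_{L^\infty(B_2^+)}+\|G\|_{C^\delta(B_2^+)}\big).
\]
\end{lemma}

\begin{proof}
Suppose not. Then there are $U_n,G_n,\mathbb A_n$ and points $z_n,z_n'\in B_1^+$ such that, with $s_n=|z_n-z_n'|$,
\[
[DU_n]_{\delta,B_2^+}=1,\quad \|DU_n\|_\infty+\|G_n\|_{C^\delta}\to0,\quad |DU_n(z_n)-DU_n(z_n')|>\epsilon s_n^\delta .
\]
Necessarily $s_n\to0$. Let $S_n=\mathbb A_nDU_n+G_n$. The equation reads $aS_ne_d+z_d\Div S_n=0$, so $S_ne_d=0$ on $\{z_d=0\}$. Define $\sigma_n=(z_n)_d/s_n$ and
\begin{align*}
V_n(\zeta)&=s_n^{-1-\delta}\big(U_n(z_n+s_n\zeta)-U_n(z_n)-s_nDU_n(z_n)\zeta\big),\\
\tilde S_n(\zeta)&=s_n^{-\delta}\big(S_n(z_n+s_n\zeta)-S_n(z_n)\big),\qquad c_n=s_n^{-\delta}S_n(z_n)e_d .
\end{align*}
Then $[DV_n]_\delta\le1$ and $|c_n|\le C\sigma_n^\delta$. Moreover, $\tilde S_n-\mathbb A_n(z_n)DV_n\to0$ locally uniformly, and
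\[
\Div\big((\zeta_d+\sigma_n)^a(\tilde S_n+c_n\otimes e_d)\big)=0 .
\]

Pass to a subsequence. If $\sigma_n$ is bounded, translate the boundary to $\{\zeta_d=0\}$. If $\sigma_n\to\infty$, divide the equation by $\sigma_n^a$; the contribution of $c_n$ is then $O(\sigma_n^{\delta-1})$ on compact sets. In the limit we obtain a function $V$, with $[DV]_\delta\le1$ and $DV$ not constant, which solves
\begin{equation}\label{limit}
\Div\big(\varpi(\mathbb A_\infty DV+c\otimes e_d)\big)=0 .
\end{equation}
Here $\mathbb A_\infty$ and $c$ are constant. Either $\varpi=\zeta_d^a$ on the half-space, or $\varpi=1$ on $\R^d$.

Let $W$ be a mollification of $V$ in the horizontal variables $\zeta'$, and let $\bar\p^l$ be a horizontal derivative of order $l\ge1$. Then $\bar\p^lW$ solves \eqref{limit} with $c=0$. Test this equation with $\chi^2\bar\p^lW$, where $\chi$ is a cut-off function. There is no boundary term, since $\varpi$ vanishes on the boundary. Iterating the resulting Caccioppoli inequality gives, for $L\ge1$,
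\[
\int_{|\zeta|<L}\varpi|D\bar\p^lW|^2\le C_lL^{-2l}\int_{|\zeta|<2^lL}\varpi|DW|^2\le C_{l,W}\,L^{d+a+2\delta-2l}.
\]
Letting $L\to\infty$ with $l$ large, we see that $DW$ is a polynomial in $\zeta'$ for each $\zeta_d$. As it grows at most like $|\zeta'|^\delta$, it is independent of $\zeta'$.

Thus $DV$ depends only on $\zeta_d$, and so $\bar\p V$ is constant. By \eqref{limit}, $\varpi\,((\mathbb A_\infty DV)e_d+c)$ is constant. In the half-space this constant is zero, because $\varpi$ vanishes on the boundary. In both cases $(\mathbb A_\infty DV)e_d$ is constant. By ellipticity $V,_d$ is constant as well, which is a contradiction.
\end{proof}

\subsection{A logarithmic inequality}
The constant in the next lemma does not depend on the domain.

\begin{lemma}\label{loglem}
If $\operatorname{diam}\Omega(t)\le L$ and $\epsilon>0$, then
\[
B(t)\le C_d\,b(t)\log(2+L/\epsilon)+C_d\,\epsilon^\delta[Du]_\delta .
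\]
\end{lemma}

\begin{proof}
On $\Gamma(t)$ the normal derivative of $u$ is determined algebraically by $D_\Gamma u$, $\Div u$ and $\omega$. Hence $|Du|\le C_db$ there. A point of $\Omega(t)$ is joined to a nearest boundary point by a segment in $\overline{\Omega(t)}$, so
\begin{equation}\label{layer}
|Du|\le C_db+\epsilon^\delta[Du]_\delta\quad\text{where }\dist(\cdot,\Gamma(t))\le\epsilon .
\end{equation}

Let $g=(\Div u)I+\omega$ in $\Omega(t)$, and let $g=0$ outside. Then $\Delta u=\Div g$ in $\Omega(t)$. Let $N$ be the fundamental solution of $\Delta$, let $\varphi_\epsilon$ be a standard mollifier supported in the ball of radius $\epsilon$, and put $u_1=\varphi_\epsilon*N*\Div g$. Since $|D^2(\varphi_\epsilon*N)(y)|\le C_d(\epsilon+|y|)^{-d}$,
\[
|Du_1|\le C_db\log(2+L/\epsilon)\quad\text{in }\Omega(t).
\]
On the set $\Omega_\epsilon=\{y\in\Omega(t):\dist(y,\Gamma(t))>\epsilon\}$, the entries of $D(\varphi_\epsilon*u-u_1)$ are harmonic. On its closure, $|D(\varphi_\epsilon*u)-Du|\le\epsilon^\delta[Du]_\delta$. The maximum principle, with \eqref{layer} on $\p\Omega_\epsilon$, gives the stated bound in $\Omega_\epsilon$. In the rest of $\Omega(t)$ it follows from \eqref{layer}.
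\end{proof}

\section{The a priori estimates}

\subsection{Energy estimates: the $\p_t^m$-problem}

\begin{proposition}\label{prop:E}
We have $E(t)+\int_\Omega h(t)^2\,d\mu\le P$.
\end{proposition}

\begin{proof}
Apply $\p_t^m$ to \eqref{lag}, multiply by $\p_t^mv^i$, and integrate by parts. There is no boundary term, since $\rho_0=0$ on $\Gamma$. By \eqref{cof} and the identity $(D\p_t^mv)A=G_{m+1}$,
\[
\frac12\frac d{dt}\int_\Omega\rho_0|\p_t^mv|^2dx+\int_\Omega\tr\big[(G_m+\kappa(\tr G_m)I+R)\,G_{m+1}\big]\,w\,d\mu=0 .
\]
For a constant $C_1$, define
\[
\mathcal E=\frac12\int_\Omega\rho_0|\p_t^mv|^2dx+\int_\Omega\Big(\frac12\tr G_m^2+\frac\kappa2(\tr G_m)^2+\tr(RG_m)+C_1|\mathcal R|^2\Big)w\,d\mu .
\]
We have $\tr G_m^2=|G_m|^2-\frac12|G_m-G_m^T|^2$. By \eqref{curl}, $\mathcal E$ is therefore comparable to $E$ once $C_1$ is large.

Substitute $G_{m+1}=\p_tG_m+G_mG_1$ in the energy identity, and use \eqref{diff} and \eqref{Rt}. On $[0,t]$ we obtain
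\[
\mathcal E'\le CBE+C\int_\Omega Q\,(|G_m|+|\mathcal R|)\,w\,d\mu\le C\beta E+C\int_\Omega\frac{Q^2}{\beta}\,w\,d\mu .
\]
By \eqref{data} and \eqref{flow},
\begin{equation}\label{hE}
\int_\Omega h^2w\,d\mu\le CE+P .
\end{equation}
Integrating in time and applying \eqref{int1} at each $x$, we find
\[
E(s)\le CM_0+C\int_0^s\beta\,(E+P)\,ds',\qquad 0\le s\le t .
\]
Gronwall's inequality and \eqref{beta} give $E(t)\le P$. The bound for $h$ follows from \eqref{hE} and \eqref{flow}.
\end{proof}

\subsection{Estimates for the enthalpy}

\begin{proposition}\label{prop:r}
With $f=\Dt^2u$, we have
\[
\|Dr\|_{C^\delta}\le P,\qquad \|Dr\|_{C^{(1+\delta)/2}}+\|f\|_{C^\delta}\le P\,\overline B(t).
\]
\end{proposition}

\begin{proof}
By continuity we may assume that $t>0$. By \eqref{range}, we can choose $\sigma\in(0,1)$ so small that
\[
k:=m-1-\sigma/2=q(m-1)/2\quad\text{satisfies}\quad \delta\le1-\nu/k .
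\]
Proposition \ref{prop:E} and Fubini's theorem give $\int_\Omega H(x,t)^q\,d\mu\le P$. Hence, by \eqref{int2},
\[
\|G_2\|_{L^k(\mu)}\le P,\qquad \|G_2\|_{L^{2k}(\mu)}+\|G_3\|_{L^k(\mu)}\le P\,\overline B .
\]
Now $Dv_t=G_2F$ and $Dv_{tt}=G_3F$, while \eqref{lag} implies $\int\rho_0v_t\,dx=\int\rho_0v_{tt}\,dx=0$. Apply Lemma \ref{morrey} to $v_t=-Dr\circ\eta$ and to $v_{tt}=f\circ\eta$, noting that $1-\nu/(2k)\ge(1+\delta)/2$. We return to $\Omega(t)$ by \eqref{flow}.
\end{proof}

\subsection{Elliptic-type estimates for the velocity}
It is essential in the next estimate that $[\omega]_\delta$ is multiplied by a constant, and not by $P$.

\begin{proposition}\label{prop:u}
There is $C_*$, depending only on $d,\gamma,\delta$, such that
\[
[Du]_\delta\le C_*[\omega]_\delta+P\,\overline B(t).
\]
\end{proposition}

\begin{proof}
By \eqref{nondeg} and Proposition \ref{prop:r}, we can choose a length $\ell=1/P\le1$ with
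\[
(8\ell)^\delta[Dr]_\delta\le\tfrac1{10}\inf_{\Gamma(t)}|Dr| .
\]
In this proof, constants written as $C$ depend only on $d,\gamma,\delta$.

\smallskip\noindent\textbf{Boundary coordinates.}
Let $y_0\in\Gamma(t)$. After a rigid motion, $y_0=0$ and $Dr(0)=\lambda e_d$, with $\lambda\ge P^{-1}$. Define $\Phi(y)=(y',r(y)/\lambda)$ on $\{d_t(y,0)<8\ell\}$. On this set,
\[
|D\Phi-I|\le\tfrac1{10},\qquad \ell^\delta[D\Phi]_\delta\le\tfrac1{10}.
\]
Thus $\Phi$ is a local diffeomorphism of manifolds with boundary into $\{z_d\ge0\}$.

Lifting a path by $\Phi$ increases its length by a factor of at most $10/9$. Hence every segment from $0$ in $B_{4\ell}^+$ lifts. The lifts define a smooth right inverse $\Psi$ of $\Phi$ on $B_{4\ell}^+$, and
\[
d_t(\Psi(z),\Psi(z'))\le\tfrac{10}9|z-z'| .
\]
Let $\mathcal B=\{d_t(y,0)<\ell\}$. By uniqueness of lifts, $\Psi\circ\Phi$ is the identity on $\mathcal B$. Also $\Phi(\mathcal B)\subset B_{2\ell}^+$, and $|\Phi(y)-\Phi(y')|\le\frac{11}{10}d_t(y,y')$ for $y,y'\in\mathcal B$.

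\smallskip\noindent\textbf{The estimate near the boundary.}
Put $U=u\circ\Psi$, $L=(D\Psi)^{-1}$ and $\mathcal J=\det D\Psi$. Since $r\circ\Psi=\lambda z_d$, equation \eqref{ell2} becomes $\Div(z_d^a(\mathbb ADU+G))=0$, where
\begin{gather*}
\mathbb AX=\mathcal J\,\mathcal A(XL)L^T,\qquad G=-\mathcal J\,(\omega\circ\Psi)L^T-g\otimes e_d,\\
g(z)=\frac a\lambda\int_0^1s^{a-1}(\mathcal J\,f\circ\Psi)(z',sz_d)\,ds .
\end{gather*}
Here we used $\p_{z_d}(z_d^ag)=a\lambda^{-1}z_d^{a-1}\mathcal J\,f\circ\Psi$. On $B^+_{4\ell}$ we have $\mathbb AX:X\ge C^{-1}|X|^2$ and $\|\mathbb A\|_\infty+\ell^\delta[\mathbb A]_\delta\le C$. By Proposition \ref{prop:r},
\[
[DU]_\delta\le C[Du]_\delta+P\overline B,\qquad [G]_\delta\le C[\omega]_\delta+P\overline B,\qquad \|DU\|_\infty+\|G\|_\infty\le P\overline B .
\]
Lemma \ref{schauder}, rescaled by $2\ell$, now yields
\[
[Du]_{\delta,\mathcal B}\le C\epsilon[Du]_\delta+C_\epsilon[\omega]_\delta+C_\epsilon P\overline B .
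\]
We fix $\epsilon$ so that $C\epsilon\le1/2$.

\smallskip\noindent\textbf{The interior estimate.}
Suppose that $\dist(y,\Gamma(t))\ge\ell/2$. On the ball of radius $\ell/4$ about $y$ we have $r\ge P^{-1}$, so \eqref{ell1} gives $|D\Div u|\le P\overline B$. The interior Schauder estimate for $\Delta u=\Div((\Div u)I+\omega)$ then bounds the seminorm of $Du$ on the ball of radius $\ell/8$ by $C[\omega]_\delta+P\overline B$.

Every pair of points with $d_t(y,y')<\ell/8$ is covered by one of these two estimates. For the other pairs, the H\"older quotient is at most $PB$. Therefore
\[
[Du]_\delta\le\tfrac12[Du]_\delta+C[\omega]_\delta+P\overline B .
\]
The seminorm $[Du]_\delta$ is finite because the solution is smooth, and the proposition follows.
\end{proof}

\subsection{Curl estimates}

\begin{proposition}\label{prop:curl}
We have $\overline B(t)+[Du(t)]_\delta\le P$.
\end{proposition}

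\begin{proof}
Let $X=1+\sup_{s\le t}[Du(s)]_\delta$. Compare $G_1(x,s)$ with its $\mu$-average over the ball of radius $\epsilon\le1$ about $x$. By \eqref{flow}, \eqref{measure} and Proposition \ref{prop:E},
\[
B(s)\le P\epsilon^\delta X+C\epsilon^{-\nu/2}\|G_1(s)\|_{L^2(\mu)}\le P\big(\epsilon^\delta X+\epsilon^{-\nu/2}\big).
\]
Choosing $\epsilon^{\delta+\nu/2}=1/X$, we obtain
\begin{equation}\label{sub}
\overline B(t)\le PX^\vartheta,\qquad\vartheta=\frac{\nu}{\nu+2\delta}<1 .
\end{equation}
Proposition \ref{prop:u} then gives
\begin{equation}\label{DuX}
[Du(s)]_\delta\le C_*[\omega(s)]_\delta+PX^\vartheta,\qquad s\le t .
\end{equation}

The length of a curve transported by the flow changes at a logarithmic rate of at most $B$. Hence, for $s'\le s$,
\[
d_{s'}(\eta(x,s'),\eta(x',s'))\le\frac{\Lambda(s)}{\Lambda(s')}\,d_s(\eta(x,s),\eta(x',s)).
\]
Integrate \eqref{vort} along the paths of $x$ and $x'$, subtract, and use $|\omega|\le2B$. For $Z(s)=\Lambda(s)^{-\delta}[\omega(s)]_\delta$ we find
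\[
Z(s)\le M_0+C\int_0^sB\,\Lambda^{-\delta}\big([\omega]_\delta+[Du]_\delta\big)ds'\le M_0+C\int_0^sB\,\big(Z+PX^\vartheta\big)ds',
\]
where the second inequality uses \eqref{DuX}. By Gronwall's inequality, $[\omega(s)]_\delta\le PX^\vartheta$ for $s\le t$. Now \eqref{DuX} gives $X\le PX^\vartheta$, so $X\le P$. The bound for $\overline B$ follows from \eqref{sub}.
\end{proof}

\subsection{The a priori bound}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{prop:E}, \ref{prop:r} and \ref{prop:curl}, together with \eqref{nondeg}, show that $\mathcal N(t)\le C\Lambda(t)^C$. This is \eqref{main1}.

In particular, $\Lambda'=(1+B)\Lambda\le C\Lambda^{C+1}$ with $\Lambda(0)=1$. Thus $\Lambda\le2$ up to a time $T_0$ which depends only on this constant. This gives the last assertion of the theorem.

Finally, $\operatorname{diam}\Omega(t)\le P$ and $[Du]_\delta\le P$. Lemma \ref{loglem} with $\epsilon^\delta=1/P$ gives
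\[
\frac d{dt}\log\Lambda=1+B\le C(1+b)(1+\log\Lambda).
\]
Hence $1+\log\Lambda(t)\le\exp\big(Ct+C\int_0^tb\,ds\big)$, and \eqref{main2} follows from \eqref{main1}.
\end{proof}

\subsection{Continuation}
We use the following special case of the existence and continuation theorems of Ifrim and Tataru \cite[Theorems 2 and 4]{IT}. Smooth data satisfying \eqref{vac} generate a unique smooth solution on a maximal interval $[0,T^*)$. If $T^*<\infty$, then the following three conditions cannot all hold uniformly on $[0,T^*)$:
\begin{enumerate}
\item the maps $\eta(t)$ are bi-Lipschitz for the Euclidean distance, so that the boundary stays away from self-intersection;
\item $|Dr|$ is bounded below on $\Gamma(t)$;
\item $\|Du\|_\infty$ and the Euclidean $C^{1/2}$ norm of $Dr$ are bounded.
\end{enumerate}

\begin{proof}[Proof of Corollary \ref{cont}]
Suppose that $\int_0^{T^*}b\,dt<\infty$. By \eqref{main2}, $\mathcal N$ is bounded on $[0,T^*)$, and hence so is $\Lambda$. Then $F_t$ and $v_t$ are bounded. By \eqref{flow}, $\eta(t)$ converges in $C^1(\overline\Omega)$ to an immersion $\eta^*$.

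If $\eta^*$ were injective, then (1) would hold. The distance $d_t$ would be uniformly comparable to the Euclidean distance, and the bound on $\mathcal N$ would give (2) and (3). This is impossible. Hence $\eta^*(x)=\eta^*(x')$ for some $x\ne x'$.

Suppose that $x\in\Omega$, and take a small ball about $x$ which does not contain $x'$. By the inverse function theorem, for $t$ near $T^*$ the image of this ball under $\eta(t)$ contains a fixed neighborhood of $\eta^*(x)$. It therefore contains $\eta(x',t)$, which contradicts the injectivity of $\eta(t)$. So $x\in\Gamma$, and by symmetry $x'\in\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torus}]
Take $\Omega=\mathbb T^d$, and replace $\dist(\cdot,\Gamma)$ by $1$. Then \eqref{measure}, Lemmas \ref{morrey} and \ref{interp}, and Propositions \ref{prop:E}--\ref{prop:curl} hold with the same proofs. Only the interior part of the proof of Proposition \ref{prop:u} is needed, since $r\ge P^{-1}$ everywhere.

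Lemma \ref{loglem} holds with $L=1$ and $b=\|\Div u\|_\infty+\|\omega\|_\infty$. Indeed, with $N$ the periodic Green function, $\varphi_\epsilon*u-u_1$ is harmonic on $\mathbb T^d$ and hence constant.

As in the proof of Theorem \ref{main}, $\Lambda$, $Du$ and $Dr$ are bounded on $[0,T^*)$. It follows that $u$ is bounded, and that $\rho$ stays in a compact subset of $(0,\infty)$. A smooth solution of a symmetrizable hyperbolic system can be continued as long as it is bounded in $C^1$ and takes its values in a compact subset of the state space \cite[Chapter 2]{Ma}. This completes the proof.
\end{proof}

\end{document}
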